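\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Real}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\nd}{\mathfrak n}
\newcommand{\Td}{\widetilde}
\newcommand{\pr}{\partial}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Diffusion and equidistribution of zero curves]
{Diffusion and equidistribution of zero curves on strongly pseudoconvex CR manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact embeddable strongly pseudoconvex CR manifold of dimension $2n+1\geq3$, with an arbitrary contact form. We consider $n$ Gaussian CR functions with frequencies concentrated in a band of width $k^{1-a}$ about $k$, where $a>0$ is small. We prove that a single curve of their common zeros stays close, for a time which is a power of $k$, to a path of the hypoelliptic diffusion generated by the Reeb vector field plus a multiple of order $k^{-a}$ of the sub-Laplacian.

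It follows that a single zero curve is equidistributed, whatever the Reeb dynamics may be. For a transversal CR $S^1$ action, its projection converges to Brownian motion on the quotient.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

The zeros of random holomorphic sections of high powers of a positive line bundle are equidistributed, by a theorem of Shiffman-Zelditch \cite{sz}. The speed of convergence \cite{ds}, the local scaling limit \cite{bsz1} and the fluctuations \cite{guo} are also understood. Hsiao-Shao \cite{hs} proved equidistribution theorems on CR manifolds with an $S^1$ action and on strongly pseudoconvex domains. Herrmann-Hsiao-Marinescu-Shen \cite{hhms} removed the $S^1$ action by using CR functions with frequencies in a band.

These theorems describe the zero set as a whole and do not say where any one component goes. In dimension $2n+1$, the common zeros of $n$ CR functions form a link. If the functions lie in one Fourier component of an $S^1$ action, this link is a union of orbits, so it is equidistributed although none of its components is. With many frequencies, the question becomes the CR counterpart of a problem on vortex lines of random waves \cite{bd}. Simulations indicate that such lines are Brownian at large scales \cite{odfp,td}. In this paper we determine the large scale law of an individual zero curve of random CR functions.

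Let $X$ be a compact connected strongly pseudoconvex CR manifold of dimension $2n+1$, $n\geq1$. We assume that $X$ is embeddable. This holds if $n\geq2$, if $X$ bounds a strongly pseudoconvex domain, or if $X$ has a transversal CR $S^1$ action. Fix a contact form $\alpha$ with positive Levi form. Let $T$ be its Reeb vector field and $\varphi_\theta$ the flow of $T$. We give $H=\ker\alpha$ the metric $\frac12d\alpha(\cdot,J\cdot)$ and $X$ the volume form $dv=\alpha\wedge(d\alpha)^n/(2^nn!)$. Let $\Delta_b=\operatorname{div}\nabla_b$ be the sub-Laplacian, $\Pi$ the Szeg\H{o} projection of $L^2(X,dv)$, and $d$ a Riemannian distance.

Fix $h\in C_0^\infty((\frac14,\frac34))$ with $h\geq0$ and $h\not\equiv0$, and let $\hat h(\nu)=\int e^{-i\nu s}h(s)ds$. For $0<a<1$ put
\begin{equation}\label{e-u}
w=k^{1-a},\qquad u_k=\Pi\,\hat h\Bigl(\frac{-iT-k}{w}\Bigr)W,\qquad
\mathcal Z_k=\{u_k=0\},
\end{equation}
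where $W$ is $\C^n$-valued complex white noise on $(X,dv)$. The components of $u_k$ are independent smooth Gaussian CR functions. If $T$ generates a CR $S^1$ action, each component has the form
\[\sum_m\hat h\Bigl(\frac{m-k}{w}\Bigr)f_m,\]
where the $f_m$ are independent standard Gaussian elements of the Fourier components $H^0_{b,m}(X)$.

With probability tending to one, $\mathcal Z_k$ is a smooth link transverse to $H$. We orient it by $\alpha$. Fix $x\in X$ and a small disc in $\exp_x(H_x)$ centered at $x$, where $\exp$ refers to the Tanaka-Webster connection. The \emph{zero curve at $x$} starts at the zero on this disc nearest to $x$ and follows $\mathcal Z_k$ in the positive direction.

\begin{theorem}\label{t-main}
There are $c=c(n)>0$ and $D=D(n,h)\in(0,\infty)$ with the following property. Let $X$, $\alpha$, $x$ be as above and let $0<a<c$. Then there are numbers
\[\varepsilon_k=\bigl(\tfrac12D+o(1)\bigr)k^{-a},\]
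a parametrization $\gamma_k$ of the zero curve at $x$, and a coupling of $u_k$ with the diffusion $Y_k$ starting at $x$ and generated by $T+\varepsilon_k\Delta_b$, such that
\[\lim_{k\to\infty}\Prob\Bigl(\sup_{0\leq\theta\leq k^c}d\bigl(\gamma_k(\theta),Y_k(\theta)\bigr)\leq k^{-c}\Bigr)=1.\]
\end{theorem}

Over bounded time intervals $\gamma_k$ therefore follows the Reeb flow, so $\theta$ is asymptotically Reeb time. The time $k^c$ is much longer than the time $k^a$ on which the diffusion becomes macroscopic. This gives equidistribution of one curve, with no assumption on the Reeb flow.

\begin{corollary}\label{c-equi}
Under the assumptions of Theorem~\ref{t-main}, for every continuous function $f$ on $X$,
\[\frac1{k^c}\int_0^{k^c}f(\gamma_k(\theta))\,d\theta\longrightarrow\frac1{\operatorname{vol}(X)}\int_Xf\,dv\quad\text{in probability}.\]
In particular, the single component of $\mathcal Z_k$ containing $\gamma_k$ converges to $X$ in Hausdorff distance, in probability.
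\end{corollary}

In the setting of the first part of \cite{hs} we obtain an invariance principle.

\begin{corollary}\label{c-bm}
Suppose in addition that $T$ generates a CR $S^1$ action, and let $\pi:X\to X/S^1$ be the projection. Then $\theta\mapsto\pi(\gamma_k(k^a\theta/D))$ converges in law, uniformly on compact intervals, to Brownian motion on the K\"ahler orbifold $X/S^1$ starting at $\pi(x)$.
\end{corollary}

For example, the Hopf projection of a zero curve of the random function \eqref{e-u} on $S^3$ converges to Brownian motion on $S^2$.

\begin{remark}\normalfont
The field $u_k$ decorrelates over the distance $k^{-1/2}$ along $H$ and $1/w$ along $T$. In unit Reeb time a zero thus makes $w$ horizontal steps of size $k^{-1/2}$, which explains the order $w/k$ of $\varepsilon_k$. The constant $D$ is the diffusivity of a zero in a flat model (Proposition~\ref{p-flat}).
\end{remark}

\begin{remark}\normalfont
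The exponent $a$ may be arbitrarily small, but the proof does not reach $a=0$, which is the bandwidth used in \cite{hhms}. It also uses that $h$, rather than $\hat h$, has compact support. We make no claim about the isotropic waves of \cite{bd}.
\end{remark}

Several ideas come from elsewhere. The flat model resembles a tracer in an incompressible Gaussian flow with finite dependence range in time, for which Komorowski-Papanicolaou \cite{kp} proved an invariance principle. Zeros of Gaussian analytic functions with diffusing coefficients, a different dynamics, were studied in \cite{pv,ho}. Revealing the randomness along a trajectory and controlling its returns is the strategy of \cite{es,egh} for lattice models. We also use the standard methods of martingale approximation and perturbed test functions (see \cite{ek}). Here the main difficulties are to exclude a drift, which must be done to high accuracy, and to pass through the places where the curve meets its own past.

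Section~\ref{s-prelim} fixes notation and coordinates, and Section~\ref{s-kernel} estimates the kernel of the operator in \eqref{e-u}. Section~\ref{s-flat} treats the flat model. In Section~\ref{s-explore} we compute the generator of a zero curve in unexplored territory, and in Section~\ref{s-return} we bound its returns. The main results are proved in Section~\ref{s-proof}.

\section{Preliminaries}\label{s-prelim}

\subsection{Standard notations}
Put
\[\delta=w/k=k^{-a},\qquad R=\lfloor k^\eta\rfloor.\]
The letter $C$ denotes constants which may depend on $X$, $h$, $a$ and may change from line to line. An exponent $C$ never depends on $\eta$. The number $\eta>0$ is chosen last, so that each $R^C$ is smaller than the fixed positive powers of $k$ with which it is compared. All assertions are for large $k$. An event is \emph{overwhelming} if its complement has probability $O(k^{-\infty})$.

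For $(z,t)\in\C^n\times\Real$ we call $t$ the \emph{height}. The \emph{box of size $r$} is $\{|z|\leq r,\ |t|\leq r\}$. For a map $U$ with values in $\C^n=\Real^{2n}$, put
\[\sigma(dU)=\min_{|v|=1}|v\cdot dU|,\qquad \nd(U)=|U|+\sigma(dU)^2.\]
A regular zero curve is oriented so that it goes upwards where $\det_\Real d_zU>0$.

\subsection{CR manifolds}
On the bundle of unitary frames of $H$, let $E_z$, $z\in\C^n$, be the standard horizontal vector fields of the Tanaka-Webster connection, and let $E_0$ be the lift of $T$. For a frame $e$ put
\[e\cdot(z,t)=\exp(tE_0/w)\exp(E_z/\sqrt k)\,e,\]
and let $\Xi_e(z,t)\in X$ be its base point. Fix a small $\theta_0>0$ such that every \emph{chart} $\Xi_e$ is an embedding for $|z|\leq10\theta_0\sqrt k$, $|t|\leq10\theta_0w$. Two frames at one point give charts which differ by a unitary rotation. At the center of a chart, $\pr_t=T/w$ and $\Delta_z=\Delta_b/k$.

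Modulo vertical fields, $[E_z,E_{z'}]$ is a constant multiple of $E_0$, and $[E_0,E_z]$ is a combination of the $E_{z'}$. Take $k=w=1$ for a moment, and give $z$ weight one and $t$ weight two. Taylor's formula then shows that $\alpha$, the CR vector fields and the changes of chart agree with those of the Heisenberg group, up to terms whose weight is higher by two (compare \cite{jl}). On that group $\alpha=dt+\im(\bar z\cdot dz)$, the basic CR functions are $z$ and $t+\frac i2|z|^2$, and the translations are
\[(z,t)\mapsto(\zeta+z,\ t_0+t+\im(\zeta\cdot\bar z)).\]

\begin{lemma}\label{l-chart}
Let $e'=e\cdot(\zeta,t_0)$, with $|\zeta|\leq\theta_0\sqrt k$ and $|t_0|\leq5\theta_0w$. For $|z|\leq\theta_0\sqrt k$,
\[\Xi_{e'}(z,t)=\Xi_e\bigl(Z(z),\,t_0+t+\delta\Theta(z)\bigr),\]
where $Z(0)=\zeta$, $\Theta(0)=0$ and
\[dZ=\mathrm{Id}+O\Bigl(\frac{|t_0|}w+\frac{|\zeta|^2+|z|^2}k\Bigr),\qquad d\Theta=O(|\zeta|+|z|).\]
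The higher derivatives of $Z$ are $O(k^{-1/2})$, and those of $\Theta$ are $O(1)$. If $|\zeta|,|z|,|t_0|\leq R^C$, then, with any fixed number of derivatives in all variables,
\begin{equation}\label{e-chart}
Z=\zeta+z+O(R^C/w),\qquad\Theta=\im(\zeta\cdot\bar z)+O(R^C/w).
\end{equation}
\end{lemma}

\begin{proof}
The form of the transition follows from $\Xi_e(z,t)=\varphi_{t/w}\Xi_e(z,0)$. Before scaling we have $Z=\zeta+z+O(|z|(|t_0|+|\zeta|^2+|z|^2))$, which gives the assertions on $Z$. Next, $\Xi_e^*\alpha=dt/w+\beta_e/k$, where $\beta_e=\im(\bar z\cdot dz)+O(|z|^3/k)$ is independent of $t$. Hence $d\Theta=\beta_{e'}-Z^*\beta_e$, which gives the assertions on $\Theta$.
\end{proof}

\section{Uniform estimate of the filtered Szeg\H{o} kernel}\label{s-kernel}

The kernel of the operator in \eqref{e-u} is
\[K(x,y)=\int w\,h(ws)e^{iks}\,\Pi(x,\varphi_sy)\,ds.\]
Let $(z,t)$ be the coordinates of $y$ in a chart centered at $x$. Define $\Td K$ by multiplying $K$ by $\chi_0(|z|/R)\chi_1(-t)$ and extending by zero. Here $\chi_0\in C_0^\infty((-1,1))$ equals one on $[-\frac12,\frac12]$, and $\chi_1\in C_0^\infty((\frac14,\frac34))$ equals one near $\operatorname{supp}h$. Put
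\begin{align*}
\kappa_\delta(z,t)&=\frac{\chi_0(|z|/R)\chi_1(-t)}{2\pi^{n+1}}
\int_{|\delta\nu|<1/2}\hat h(\nu)(1+\delta\nu)^ne^{-i\nu t-(1+\delta\nu)|z|^2/2}\,d\nu,\\
\kappa_0(z,t)&=\pi^{-n}h(-t)e^{-|z|^2/2}.
\end{align*}

\begin{proposition}\label{p-kernel}
We have $K-\Td K=O(k^{-\infty})$ in $C^\infty(X\times X)$, and
\[\Td K(x,y)=wk^ne^{-it/\delta}\bigl(\kappa_\delta(z,t)+O(R^C/k)\bigr).\]
The error bound holds with any fixed number of derivatives in $(z,t)$ and in the frame.
\end{proposition}

\begin{proof}
By Boutet de Monvel-Sj\"ostrand \cite{bs}, $\Pi$ is smooth off the diagonal. Near the diagonal it equals $\int_0^\infty e^{i\lambda\psi}s\,d\lambda$ modulo a smooth kernel, where $s\sim\sum s_j\lambda^{n-j}$. By the Malgrange preparation theorem we may assume, in unscaled coordinates $(z,t)$ for $y$ centered at $x$, that $\psi=-t+q(z)$, that $q$ vanishes to second order, and that $s$ is independent of $t$. Then $s_0=1/(2\pi^{n+1})$ on the diagonal (see \cite{hsh}). We claim that
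\begin{equation}\label{e-phase}
q=\tfrac i2|z|^2+O(|z|^4),\qquad s_0=s_0(0)+O(|z|^2).
\end{equation}

Write $\Pi=F(-i\psi)^{-n-1}+G\log(-i\psi)$ off the diagonal, with $F$, $G$ smooth and $F=n!s_0+O(\psi)$. Let $F_0$ be the constant value of $F$ on the diagonal. Put $f=(F/F_0)^{1/(n+1)}$ and $\Td\psi=\psi/f$. Since $\Pi$ is CR in $x$ and Hermitian, both $\bar\pr_{b,x}\Td\psi$ and $\Td\psi(x,y)+\overline{\Td\psi(y,x)}$ vanish to weight at least four.

In a chart centered at $y$, the parts of $\Td\psi(\cdot,y)$ of weights two and three are therefore CR polynomials on the Heisenberg group. They have the form
\[t+\tfrac i2|z|^2+P_2(z),\qquad P_3(z)+P_1(z)\bigl(t+\tfrac i2|z|^2\bigr),\]
with $P_j$ holomorphic of degree $j$. Exchanging $x$ and $y$ replaces $(z,t)$ by $(-z,-t)$, up to terms of weight higher by two. The symmetry first gives $P_2+\bar P_2=0$, so $P_2=0$ for every $y$. It then gives $P_3=\bar P_3$ and $P_1=-\bar P_1$, so these vanish too. Comparing the terms of weight at most three in $\psi=f\Td\psi$ shows that $q$ has the asserted form and that $f$ has no term of weight one. This proves \eqref{e-phase}.

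In scaled coordinates we now have, modulo $O(k^{-\infty})$,
\[K=\int_0^\infty\hat h\Bigl(\frac{\lambda-k}w\Bigr)e^{i\lambda(-t/w+q(z/\sqrt k))}s\,d\lambda.\]
Substitute $\lambda=k(1+\delta\nu)$. The range $|\delta\nu|\geq\frac12$ is negligible because $\hat h$ decreases rapidly. The range $|z|\geq R/2$ is then negligible by \eqref{e-phase}. For $|z|\leq R$, expand $e^{i\lambda q}s$ to any fixed order in $\delta\nu$. Each term contributes a derivative of $h$ at $-t$, and each further order gains a factor $O(\delta R^2)$ in the remainder. Thus the cut-off $\chi_1$ also has a negligible effect. The stated approximation follows from \eqref{e-phase}.
\end{proof}

Let $\Td u=\int\Td K(\cdot,y)\,dW(y)$. In a chart, multiply $\Td u$ and $W$ by $e^{-it/\delta}$. Normalize the noise to be standard white noise on a box of size $R^C$, and complete it outside by independent noise. Up to a constant factor, $\Td u$ becomes a field which we denote by $U^X$. From the same noise we form the \emph{Heisenberg field} and the \emph{flat field}
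\begin{align*}
U^H(z,t)&=\int e^{i\im(z\cdot\bar z')}\kappa_\delta\bigl(z'-z,\,t'-t-\delta\im(z\cdot\bar z')\bigr)\,dW(z',t'),\\
U^0(z,t)&=\int e^{i\im(z\cdot\bar z')}\kappa_0(z'-z,\,t'-t)\,dW(z',t').
\end{align*}
Proposition~\ref{p-kernel} and \eqref{e-chart} compare the three kernels in $L^2(dz'dt')$, together with their derivatives. By Sobolev's inequality and Gaussian tail bounds, the estimates
\begin{equation}\label{e-close}
\|U^X-U^H\|_{C^2}\leq R^C/w,\quad\|U^H-U^0\|_{C^2}\leq R^C\delta,\quad\|U^0\|_{C^2}\leq R^C
\end{equation}
hold on the box of size $4R$ with overwhelming probability.

\section{Zeros of the flat model}\label{s-flat}

The map $e^{|z|^2/2}U^0(z,t)$ is entire in $z$. The law of $U^0$ is invariant under time shifts, unitary rotations, and the magnetic translations
\[\tau_\zeta f(z,t)=e^{i\im(\zeta\cdot\bar z)}f(z+\zeta,t),\]
which act in the same way on the noise. We begin with a quantitative form of Bulinskaya's lemma.

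\begin{lemma}\label{l-nondeg}
Let $U_1,\dots,U_m$ be jointly Gaussian maps to $\Real^{2n}$, with $m$ fixed. Suppose that $U_i$ is defined on the unit neighborhood of a set $Q_i\subset\Real^d$ of diameter at most $R^C$, where $d\in\{2n,2n+1\}$. Assume that $\|U_i\|_{C^2}\leq R^C$ with overwhelming probability. Assume also that for all points $q_i$ and unit vectors $v_i$, the vector $(U_i(q_i),v_i\cdot dU_i(q_i))_{i\leq m}$ has density at most $R^C$. Then for $0<s<1$,
\[\Prob\bigl(\inf_{Q_i}\nd(U_i)<s^2\text{ for all }i\bigr)\leq R^Cs^{2m}+O(k^{-\infty}).\]
\end{lemma}

\begin{proof}
If $\nd(U_i)(q)<s^2$, then $dU_i(q)$ has norm less than $s$ on a subspace of dimension $d-2n+1$. Take a box about $q$ with sides $s$ in these directions and $s^2$ in the others. It has volume $s^{d+2n-1}$, and on it $|U_i|\leq R^Cs^2$ and $\sigma(dU_i)\leq R^Cs$. Using an $s$-net of unit vectors $v_i$, we see that these inequalities hold at prescribed points $q_1,\dots,q_m$ with probability at most $R^Cs^{m(d+2n+1)}$. Integrate over the points and apply Markov's inequality.
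\end{proof}

At the origin, $U^0$, $\pr_zU^0$ and $\pr_tU^0$ are independent nondegenerate complex Gaussians. By magnetic translation, the covariance of $(U^0,v\cdot dU^0)$ is at least $R^{-C}$ on a box of size $R^C$. The comparison of kernels gives the same bound for $U^H$ and $U^X$. So the lemma applies with $m=1$ to all three fields and to their restrictions to a fixed height.

\begin{lemma}\label{l-path}
With probability $1-O(R^{-\infty})$ the following holds on $\{|z|\leq3R,\ |t|\leq3\}$. We have $|\pr_tU^0|\leq\log R$, and for $t\in R^{-1/2}\mathbb Z$ every path in $\{z:|U^0(z,t)|\leq R^{-1/4}\}$ has diameter less than one.
\end{lemma}

\begin{proof}
By invariance and a union bound it suffices to work in a fixed box about the origin. There $\|U^0\|_{C^1}\leq\log R$ with probability $1-O(R^{-\infty})$.

Fix $m$ and put $s=R^{-1/4}$. A path of diameter one meets $m$ parallel real hyperplanes from a fixed finite family. Take an $s$-net on each hyperplane. The values of $U^0(\cdot,t)$ at $m$ uniformly separated points have a bounded joint density, since Fock kernels at distinct points are linearly independent. The probability of such a path is therefore at most
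\[C_ms^{-(2n-1)m}(s\log R)^{2nm}+O(R^{-\infty}).\]
As $m$ is arbitrary, the lemma follows.
\end{proof}

The proof of Lemma~\ref{l-nondeg}, on a fixed box with $s\to0$, shows that almost surely $dU^0$ is surjective at every zero. At a zero $d_zU^0$ is complex linear, hence invertible. So the zeros move smoothly with $t$. On the event of Lemma~\ref{l-path}, those starting in $|z|\leq R$ move by $O(\sqrt R)$ in unit time. Letting $R\to\infty$, we see that they never escape to infinity.

Let $W$ be white noise on $\C^n\times[0,1]$. It determines $U^0(\cdot,1)$. The zeros of this map have a finite intensity $\iota$ and a locally integrable pair correlation function \cite{bsz1,bsz2}. The Palm measure $\mu$, which is the law of the noise seen from a zero, is defined by
\begin{equation}\label{e-palm}
\E\sum_{\zeta:\,U^0(\zeta,1)=0}\Phi(\zeta,\tau_\zeta W)=\iota\iint\Phi(\zeta,\omega)\,d\zeta\,d\mu(\omega).
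\end{equation}
In all Markov states below, we identify noises which differ by a constant factor of modulus one.

Given $\omega_j$, place it at heights $[-1,0]$ and place an independent noise $W_j$ at heights $[0,1]$. Follow the zero at the origin to its position $\xi_{j+1}$ at height one, and put $\omega_{j+1}=\tau_{\xi_{j+1}}W_j$. This is the \emph{flat chain}. Put $S_m=\xi_1+\dots+\xi_m$.

\begin{proposition}\label{p-flat}
The measure $\mu$ is stationary, and under it $\xi_1$ has all moments. The powers of the transition operator $P$ decay exponentially on the functions of mean zero in $L^2(\mu)$. There is $D\in(0,\infty)$ such that, in the stationary chain,
\[\E\,[S_m\otimes S_m-S_{m-1}\otimes S_{m-1}]\longrightarrow D\,\mathrm{Id}_{\Real^{2n}}.\]
\end{proposition}

\begin{proof}
The motion from height zero to height one is a bijection of zero sets which commutes with all $\tau_\zeta$. By the mass transport principle it preserves the Palm measure. Lemma~\ref{l-path}, the Cauchy-Schwarz inequality and the second moment of the number of zeros in a ball show that $\xi_1$ has all moments.

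Glue the successive noises in the original coordinates, and apply \eqref{e-palm} to the last one. This shows that $(\omega_0,S_m,\omega_m)$ has a density $q_m(\omega,\zeta,\omega')\leq\iota$ with respect to $\mu\otimes d\zeta\otimes\mu$. Here $q_m/\iota$ is the probability, over the intermediate noises, that the origin is joined to $(\zeta,m)$ when the first noise is $\omega$ and the last is $\tau_\zeta^{-1}\omega'$. By Cauchy-Schwarz,
\[\iint\Bigl(\int q_1\,d\zeta\Bigr)^2d\mu\,d\mu\leq C\,\E(1+|\xi_1|)^{2n+1}<\infty.\]
So $P$ is a Hilbert-Schmidt operator.

We show that $q_4>0$ almost everywhere. Let $[b_-,b_+]$ be the convex hull of $\operatorname{supp}h$, and put $f_t=e^{|z|^2/2}U^0(\cdot,t)$. The first noise determines the initial zero up to height $b_-$. The last noise determines the final zero back to height $3+b_+$. Let $l_1$ and $l_3$ be the linearizations of $f_{b_-}$ and $f_{3+b_+}$ at these two zeros. Singular matrices have real codimension two. So there is a complex affine map $l_2$ such that the segments $[l_1,l_2]$ and $[l_2,l_3]$ consist of invertible maps.

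Add $\Lambda e^{-|z|^2/2}l_i(z)$ to the noise at heights $[i-1,i]$, for $i=1,2,3$. This adds to $f_t$ the map
\[\Lambda\sum_{i=1}^3m_i(t)l_i,\qquad m_i(t)=\int_{i-1}^ih(t-s)\,ds\geq0.\]
It vanishes for $t\notin(b_-,3+b_+)$ and is invertible for the other $t$. For $t$ near $b_-$, Rouch\'e's theorem gives exactly one simple zero in a small ball about the zero of $l_1$, for all $\Lambda\geq0$. The same holds at the other end. In between, for large $\Lambda$, there is a unique zero near that of $\sum m_il_i$. Thus for almost every intermediate noise the two zeros are joined when $\Lambda$ is large. For some fixed $\Lambda$ this has positive probability, and the Cameron-Martin theorem gives $q_4>0$.

Hence $P^4$ is compact and has a positive doubly stochastic kernel. By the equality case of Jensen's inequality, its norm on functions of mean zero is less than one.

By rotation invariance $\E\xi_1=0$. So $\chi=\sum_{j\geq0}P^j\E[\xi_1\,|\,\omega_0=\cdot\,]$ converges in $L^2(\mu)$. The limit in the statement exists and is the covariance of the martingale difference $\xi_1+\chi(\omega_1)-\chi(\omega_0)$. It is a multiple of the identity by unitary invariance. If it vanished, $\xi_1$ would be a function of $(\omega_0,\omega_1)$. This contradicts the existence of the density $q_1$.
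\end{proof}

\section{Exploration of a zero curve}\label{s-explore}

The zero curves of $U^X$ and $U^H$ need not be graphs over the height. The next lemma limits their backtracking.

\begin{lemma}\label{l-confine}
Fix $A>0$. With probability $1-O(k^{-A})$ there are heights $t_i\in R^{-1/2}\mathbb Z$ which divide $[-3,3]$ into intervals of length at most $R^{-1/3}$ and have the following property. Let $U$ be any map on an open part of $\{|z|\leq3R,\ |t|\leq3\}$ with $\|U-U^0\|_{C^1}\leq\delta^{1/2}$. Then:
\begin{enumerate}
\item[(i)] at each zero of $U$ of height $t_i$, we have $\sigma(d_zU)\geq\delta^{1/4}$ and $\det_\Real d_zU>0$;
\item[(ii)] an oriented arc of regular zeros of $U$ never descends by more than $R^{-1/3}$, and its projection to $\C^n$ has diameter $O(\sqrt R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a height $t$ stable if $\nd(U^0(\cdot,t))\geq\delta^{1/4}$ on $|z|\leq3R$. For $m$ consecutive heights in $R^{-1/2}\mathbb Z$, the covariance matrix in time has the quadratic form
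\[\frac1{2\pi}\int|\hat h(\nu)|^2\Bigl|\sum_{l=1}^my_le^{il\nu/\sqrt R}\Bigr|^2d\nu\geq R^{-C}|y|^2.\]
The inequality follows from $\hat h(0)\neq0$ and Lagrange interpolation. The covariance of $U^0$ is a product of a spatial and a temporal factor, so Lemma~\ref{l-nondeg} applies to these $m$ restrictions. They are all unstable with probability at most $R^C\delta^{m/4}$. Choose $m$ with $ma/4>A+1$, and let the $t_i$ be the stable heights in the grid.

At a zero of $U$ of stable height, $d_zU$ is within $CR\delta^{1/2}$ of a complex linear map whose least singular value is at least $\delta^{1/8}/2$. This gives (i). So an arc crosses each height $t_i$ at most once, and only upwards. Between $t_i$ and $t_{i+1}$ its points satisfy
\[|U^0(z,t_i)|\leq\delta^{1/2}+R^{-1/3}\log R\leq R^{-1/4}.\]
Now (ii) follows from Lemma~\ref{l-path}.
\end{proof}

If all zeros of $U$ are regular, an arc starting well inside the domain therefore either keeps rising, or closes up between two consecutive heights $t_i$. In the second case we call it a \emph{small loop}.

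\subsection{The exploration}
We construct frames $e_j$, with base points $x_j$ and
\[e_{j+1}=e_j\cdot(\zeta_{j+1},1),\qquad|\zeta_{j+1}|\leq R,\]
and points $p_{j+1}$ on the \emph{top} $\{t=1\}\cong\C^n$ of the $j$-th chart. The \emph{slab} $\Sigma_j$ is the part of $\{|z|<4R\}$, in the $j$-th chart, which lies between the top of chart $j-1$ and the top of chart $j$. For $j=0$ its lower boundary is $\{t=0\}$. By the support of $\Td K$, the restriction of $\Td u$ to the cylinder
\[Q=\{|z|\leq R,\ -\tfrac1{10}\leq t\leq\tfrac{11}{10}\}\]
of chart $j\geq1$ depends only on the noise in $\Sigma_{j-1}\cup\Sigma_j$. On the top it depends only on the noise in $\Sigma_j$.

In chart $j$ we use the gauge factor $e^{-i(j+t)/\delta}$. Suppose that $\Sigma_j$ meets no earlier slab, and let $t=b(z)=O(\delta R^C)$ be its lower boundary. Identify $\Sigma_j$ with $\{|z|<4R\}\times[0,1]$ by the map $t\mapsto t+b(z)\chi_2(t)$, where $\chi_2$ is a fixed cut-off with $\chi_2(0)=1$ and support in $t<\frac1{10}$. After normalization and independent completion, the noise in $\Sigma_j$ becomes a white noise $W_j$ on $\C^n\times[0,1]$.

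The field $U^X_j$ on $Q$ is a function of $(e_{j-1},W_{j-1},\zeta_j,W_j)$. The same construction on the Heisenberg group, where \eqref{e-chart} has no error terms, defines $U^H_j$ as a function of $(W_{j-1},\zeta_j,W_j)$ alone. Gluing by $\tau_{\zeta_j}$ defines $U^0_j$. On the top, $U^H_j$ and $U^0_j$ depend only on $W_j$. For $*\in\{X,H,0\}$, let $N^*(p)$ be the zero of $U_j^*(\cdot,1)$ nearest to $p$, if it is unique and within distance one. Otherwise let $N^*(p)=p$.

The frame $e_0$ is given, and $p_1$, with $|p_1|\leq R/2$, is chosen as a function of $W_0$. Step $j\geq1$ is as follows.
\begin{itemize}
\item Follow the zero curve of $U^X_j$ from $p_j$ in the positive direction. If it reaches the top through regular points without leaving $\{|z|\leq R/2,\ t>-\frac1{10}\}$, let $p_{j+1}$ be its first point there.
\item Otherwise the step \emph{fails}. Choose uniformly a zero $p$ of $U^H_j(\cdot,1)$ in $|z|\leq R/2$, and put $p_{j+1}=N^X(p)$. Take $p=0$ if there are no such zeros or infinitely many.
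\end{itemize}
In all cases, including $j=0$, put $\zeta_{j+1}=N^0N^H(p_{j+1})$. If $\Sigma_j$ meets an earlier slab, we follow the curve of $\Td u$ in the same way, put $p_{j+1}=0$ on failure, and put $\zeta_{j+1}=p_{j+1}$. Always $|\zeta_{j+1}-p_{j+1}|\leq2$.

Let $\F_j$ be generated by the noise in $A_j=\Sigma_0\cup\dots\cup\Sigma_{j-1}$ and the auxiliary randomness used before step $j$. The slab $\Sigma_j$ is $\F_j$-measurable. By induction, the noise outside $A_j$ is white noise conditionally on $\F_j$.

We call $j\geq1$ \emph{fresh} if no $x_i$ with $i<j-R^4$ lies in the box of size $R^3$ of chart $j$. This event belongs to $\F_j$. By \eqref{e-chart}, two slabs whose indices differ by at most $2R^4$ are disjoint. So if $j$ is fresh, none of $\Sigma_j,\dots,\Sigma_{j+4R}$ can meet an earlier slab. The corresponding $W_i$ are then independent white noises given $\F_j$.

Replacing $X$ by $H$ in the rule above defines a Markov chain with states $(W_{j-1},\zeta_j,p_j)$. We call it the \emph{Heisenberg chain}. It commutes exactly with unitary rotations.

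\begin{lemma}\label{l-compare}
Suppose that $W_{j-1}$ and $W_j$ are independent white noises given $\F_{j-1}$. The probabilities below are conditional on $\F_{j-1}$.
\begin{enumerate}
\item[(i)] Outside an event of probability $R^C/w$ the following holds. If $p_j$ is a zero of $U^X_{j-1}$, then the step from $p_j$ and the Heisenberg step from $N^H(p_j)$ end at zeros which correspond under $N^H$. They give the same $\zeta_{j+1}$.
\item[(ii)] Outside an event of probability $R^C\delta$ the following holds. If $p_j$ is a zero of $U^H_{j-1}$, then $\zeta_j$ is a flat zero and $p_j=N^H(\zeta_j)$. The Heisenberg step gives the same $\zeta_{j+1}$ as the flat chain from $\tau_{\zeta_j}W_{j-1}$.
\end{enumerate}
Moreover, from any state, a step which uses new noise ends at a zero except with probability $R^C/w$.
\end{lemma}

\begin{proof}
The bounds \eqref{e-close} hold for the $U^*_j$ with overwhelming probability, simultaneously for all $|\zeta_j|\leq R$. To see this, include $\zeta_j$ among the variables in Sobolev's inequality. The noise $W_j$ is independent of $(W_{j-1},\zeta_j)$, so the two noises glue to a white noise. Read in chart $j-1$, the fields $U^H_j$ and $U^0_j$ are thus restrictions of fields with the laws of $U^H$ and $U^0$. Lemmas~\ref{l-nondeg} and~\ref{l-confine} apply to them.

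For (i), let $r=R^C/w$ bound the difference of the fields, and let $B=R^C$ bound their $C^2$ norms. Outside probability $R^C/w$ we have $\nd\geq B^4r$ for $U^H_j$ on $Q$ and for its restrictions to the tops of charts $j-1$ and $j$. Interpolate linearly between $U^H_j$ and $U^X_j$, and between the two corresponding positions of the top of chart $j-1$. Every zero set in this family is regular and transverse to both tops. The zeros on the tops move by $O(\sqrt r/B^2)$, whereas distinct ones are at least $B\sqrt r/C$ apart. So $N^H$ and $N^X$ give the correspondence induced by the interpolation.

By Lemma~\ref{l-confine}, the arc from the moving initial point either reaches the top or is a small loop, and it stays away from the side and bottom of the permitted region. Both alternatives are open conditions on the interpolation parameter. Hence either both steps succeed with corresponding end points, or both fail. In the second case we use the same random zero for both. This proves (i). The proof of (ii) is the same with $r=R^C\delta$, and the flat field has no loops.

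For the last assertion it remains to find a zero of $U^H(\cdot,1)$ in $|z|\leq R/2$. Choose $\lfloor R^{1/3}\rfloor$ disjoint balls of radius $R^{1/3}$ there. Consider the part of the flat field generated by the noise over one ball, magnetically translated to the origin. With probability bounded below, it is within $\frac1{10}$ of $ze^{-|z|^2/2}$ on the unit ball. These events are independent, and the remaining noise contributes negligibly. By \eqref{e-close} and a degree argument, a zero exists with overwhelming probability.
\end{proof}

\subsection{The generator}
For a smooth function $g$ on $X$, put
\[\Td g_j=\E[g(x_{j+2R-1})\,|\,\F_j].\]
Let $|g|_l$ be the supremum, on the box of size $R^3$ of chart $j$, of the derivatives $\pr_z^\beta\pr_t^mg$ with $|\beta|+2m=l$. For every $j$ we have
\begin{equation}\label{e-crude}
|\Td g_j-g(x_j)|+|\Td g_{j+1}-\Td g_j|\leq R^C(|g|_1+|g|_2).
\end{equation}

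\begin{proposition}\label{p-gen}
There are numbers $v_k\to1$ and $D_k\to D$ such that, with
\[\mathcal A=\frac{v_k}wT+\frac{D_k}{2k}\Delta_b,\]
we have at every fresh index $j$
\[\bigl|\E[\Td g_{j+1}-\Td g_j\,|\,\F_j]-\mathcal Ag(x_j)\bigr|
\leq R^C\Bigl(\frac{|g|_1+|g|_2}w+|g|_3+|g|_4\Bigr).\]
\end{proposition}

\begin{proof}
Start the Heisenberg chain from any state. By Lemma~\ref{l-compare}, outside probability $R^C\delta$, the point $\zeta_1$ is a flat zero and the next $R+1$ steps agree with the flat chain. On this event the Heisenberg state at time $m$ is a fixed function of $(\zeta_m,\tau_{\zeta_m}W_{m-1})$.

Since $|\zeta_1|\leq R$, formula \eqref{e-palm} bounds the law of $\tau_{\zeta_1}W_0$, on the event that $\zeta_1$ is a flat zero, by $CR^{2n}\mu$. Proposition~\ref{p-flat} now shows that after $\lfloor\sqrt R\rfloor$ steps the laws from any two initial states are within $\frac12$ in total variation. By iteration, the Heisenberg chain has a unique stationary law and reaches it up to $O(k^{-\infty})$ in $R-1$ steps.

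By uniqueness, the stationary law is invariant under unitary rotations. Its increments $\xi^H_i$ therefore have mean exactly zero, and we may define $D_k$ and $v_k$ by
\begin{align*}
D_k\,\mathrm{Id}&=\E\Bigl[\xi^H_R\otimes\xi^H_R+\sum_{i=0}^{R-1}\bigl(\xi^H_i\otimes\xi^H_R+\xi^H_R\otimes\xi^H_i\bigr)\Bigr],\\
v_k&=1+\delta\sum_{i=0}^{R-1}\E\im\bigl(\xi^H_i\cdot\overline{\xi^H_R}\bigr).
\end{align*}
The law of $(\xi^H_0,\dots,\xi^H_R)$ is within $R^C\delta$ of its flat counterpart. Since $|\xi^H_i|\leq R$ and the flat increments have all moments, $D_k\to D$ and $v_k\to1$.

Now let $j$ be fresh. After one step, couple the exploration with the Heisenberg chain by Lemma~\ref{l-compare}(i). Given $\F_j$, the law of $(\zeta_{j+R},\dots,\zeta_{j+2R})$ is then within $R^C/w$ of that of $(\xi^H_0,\dots,\xi^H_R)$. The same argument from the index $j+R$ gives
\[\E[\zeta_{j+2R}\,|\,\F_{j+R}]=O(R^C/w).\]
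This also controls the products of $\zeta_{j+2R}$ with $\zeta_{j+1},\dots,\zeta_{j+R-1}$.

By \eqref{e-chart}, for $m\leq2R$ the coordinates of $x_{j+m}$ in chart $j$ are
\[\Bigl(\sum_{i\leq m}\zeta_{j+i},\ m+\delta\sum_{i<l\leq m}\im(\zeta_{j+i}\cdot\bar\zeta_{j+l})\Bigr)+O(R^C/w).\]
Insert them in the Taylor expansion of $g$ up to weight two, and take the conditional expectation of $g(x_{j+2R})-g(x_{j+2R-1})$. The main term is $v_k\pr_tg+\frac12D_k\Delta_zg$ at the origin, which is $\mathcal Ag(x_j)$. The errors are as stated.
\end{proof}

\section{Returns of a zero curve to its past}\label{s-return}

Cover $X$ by $O(k^{n+1})$ \emph{cells} $\Xi_e\{|z|\leq1,\ |t|\leq\frac1{100}\}$. By a maximal packing we may arrange that a box of size $R^C$ meets at most $R^{C'}$ cells. Apply \eqref{e-close} and Lemmas~\ref{l-nondeg} and~\ref{l-confine} in the chart of each cell. With probability $1-O(k^{-10})$ the following hold in all these charts:
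\begin{itemize}
\item $\|U^X\|_{C^2}\leq R^C$, and $\nd\geq k^{-n-12}$ for $U^X$ and for its restriction to the top;
\item the conclusions of Lemma~\ref{l-confine} hold for $U=U^X$.
\end{itemize}
Call this event $\Omega_0$. On it, a component of $\{\Td u=0\}$ which is not a small loop is called \emph{long}. An exploration started on a long component never fails.

By Lemma~\ref{l-confine}(i), the zeros at a height $t_i$ are $\delta^{1/4}R^{-C}$-separated. Choose such a height in $(\frac1{10},\frac15)$. On $\Omega_0$ we obtain:
\begin{equation}\label{e-strands}
\parbox{0.82\textwidth}{each cell has at most $R^C\delta^{-n/2}$ marked points, such that every arc of a long component through the cell reaches one of them before height $\frac15$.}
\end{equation}

A \emph{chain} is any sequence $(e_j,p_j)$ obtained by following a long component as in the exploration, with arbitrary choices of $\zeta_j$ subject to $|\zeta_j-p_j|\leq2$.

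\begin{lemma}\label{l-forward}
There is an event $\Omega\subset\Omega_0$, determined by $W$ and of probability $1-O(k^{-10})$, on which the following holds. For every chain and $1\leq i\leq\theta_0w$, the coordinates $(z,t)$ of $x_{j+i}$ in chart $j$ satisfy
\begin{equation}\label{e-forward}
|z|\leq R^C\sqrt i,\qquad|t-i|\leq i/10.
\end{equation}
\end{lemma}

\begin{proof}
The first bound, for all shorter intervals, implies the second. Indeed, split the interval into halves. By Lemma~\ref{l-chart} their heights add, up to an error $\delta R^Ci$. By induction $|t-i|\leq\delta R^Ci\log(2i)$.

Consider first an exploration from a fixed frame, run for $2\theta_0w$ steps. Stop it at the first index which is not fresh or at which \eqref{e-forward} fails for some pair. Let $g$ be a real coordinate of $z$ in chart $j$. By Lemma~\ref{l-chart}, in the later charts $|g|_1\leq C$, while $\mathcal Ag$ and $|g|_l$, $l\geq2$, are $O(k^{-1/2})$. By \eqref{e-crude} and Proposition~\ref{p-gen}, the increments of $\Td g$ are bounded by $R^C$ and have conditional mean $O(R^Ck^{-1/2})$.

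Azuma's inequality gives the first bound in \eqref{e-forward} for all pairs, up to and including the stopping index, with overwhelming probability. The second bound follows, and it implies freshness. So the exploration is not stopped.

On $\Omega_0$ the top of the chart of each cell carries at most $k^C$ zeros. By a union bound, \eqref{e-forward} holds for the explorations from all these zeros. The forward arc from any point of a long component is followed by one of these explorations. Hence, in a chart centered at that point, the arc satisfies $|z|\leq R^C(1+|t|)^{1/2}$ until it reaches height $\frac32\theta_0w$.

Each base point of a chain is within $O(1)$ of the arc. For an arbitrary chain, \eqref{e-forward} now follows by induction on $i$. The shorter intervals give the height bound as in the first paragraph, and the height bound gives the bound on $z$.
\end{proof}

We now fix the remaining scales:
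\[b=10^{-3},\qquad\rho=k^{-b},\qquad\ell=\lfloor k^{1-3b}\rfloor,\qquad M=\lfloor wk^{-3c}\rfloor.\]
The constant $c$ is a sufficiently small multiple of $b$, depending only on $n$. Recall that $a<c$. Thus $\ell\ll M\ll w$.

\begin{lemma}\label{l-green}
Let $y\in X$, and suppose that $x_j$ is not in $\{|z|\leq\sqrt\ell,\ |t|\leq\ell/2\}$ in a chart centered at $y$. Count the indices $i\in[j,j+2\ell]$ such that $j,\dots,i$ are fresh and $x_i$ lies in the box of size $R^4$ about $y$. Given $\F_j$, their expected number is at most $R^C\ell^{-9/10}$.
\end{lemma}

\begin{proof}
In the chart at $y$ put $r=(r_0^4+|z|^4+t^2)^{1/4}$, where $r_0$ is a large fixed power of $R$. Let $B_s$ be standard Brownian motion in $\Real^{2n}$, and let
\[g_0(z,t)=\E\int_0^\infty r^{-19/5}\bigl(z+\sqrt DB_s,\,t+s\bigr)\,ds.\]
Then $(\pr_t+\frac D2\Delta_z)g_0=-r^{-19/5}$. Since $2<\frac{19}5<2n+2$, a dyadic decomposition gives $g_0\leq Cr^{-9/5}$. By interior estimates, its derivatives of weight $l$ are $O(r^{-9/5-l})$. Let $g$ be $g_0$ times a cut-off at scale $r\sim\sqrt\ell$, with support in $\{|z|\leq\sqrt\ell/4,\ |t|\leq\ell/4\}$.

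Near this support, Lemma~\ref{l-chart} gives $|g|_l\leq Cr^{-9/5-l}$ and
\[\mathcal Ag=(\pr_t+\tfrac D2\Delta_z)g+o(r^{-19/5}).\]
The error in Proposition~\ref{p-gen} is also $o(r^{-19/5})$, because $r_0\leq r\leq C\sqrt\ell$. So at a fresh index $i$,
\[\E[\Td g_{i+1}-\Td g_i\,|\,\F_i]\leq-R^{-C}\mathbf 1_{\{x_i\text{ lies in the box}\}}+C\ell^{-19/10}.\]
We have $\Td g\geq0$ and $\Td g_j=0$. Summing up to the first index which is not fresh proves the lemma.
\end{proof}

When the curve enters explored territory, it has no new randomness with which to escape. The next proposition uses instead that only few curves pass through each explored place.

\begin{proposition}\label{p-return}
Let $j\leq2k^{1+c}$, and let $G\in\F_j$ be the event that $d(x_j,x_i)\geq\rho$ for all $i\leq j-M$ and that $p_1$ is a zero which is not on a small loop. Let $\mathcal N$ be the number of indices in $[j,j+M)$ which are not fresh. Then
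\[\E[\mathbf 1_G\,\mathcal N]\leq k^{1/9}.\]
\end{proposition}

The condition on $p_1$ only involves the field within height $R^{-1/3}$ of the top of chart $0$, so it is determined by $W_0$.

\begin{proof}
Work on $G\cap\Omega$, where the exploration is a chain. Suppose that $j'\in[j,j+M)$ is not fresh because of the point $x_i$. By Lemma~\ref{l-forward}, $j'-i>\theta_0w$, so $i\leq j-M$. Each $i$ accounts for at most $R^C$ such indices $j'$, and $p_{j'}$ lies in the box $\mathcal B_i$ of size $R^4$ about $x_i$. Also $j'>j+2\ell+1$, since in $2\ell+1$ steps the chain moves by at most $R^C\sqrt{\ell/k}+C\ell/w=o(\rho)$.

For a cell $\square$, let $V(\square,W)$ be the number of $i<j$ for which some arc, followed by a chain of at most $M$ steps, starts in $\square$ and meets $\mathcal B_i$. Put $V=0$ outside $\Omega$.

By \eqref{e-strands}, an arc meeting $\mathcal B_i$ continues to one of $R^C\delta^{-n/2}$ marked points. The arcs ending at a given point are nested, and each of them meets at most $R^CM$ cells. Hence
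\begin{equation}\label{e-count}
\sum_\square\Phi(\square)\leq R^C\delta^{-n/2}jM,\qquad\text{where }\Phi(\square)=\E[V(\square,W)\,|\,\F_j].
\end{equation}

Fix $J$ with $j+\ell<J\leq j+2\ell$. Let $W'$ be obtained from $W$ by replacing the noise in $A_J\setminus A_j$ with an independent copy. Given $\F_J$, the noise $W'$ has the law which $W$ has given $\F_j$.

The arc from $p_{J+1}$ to $p_{j+M}$ is determined by the noise in $\Sigma_J,\dots,\Sigma_{j+M}$. By Lemma~\ref{l-forward}, these slabs miss $\Sigma_j,\dots,\Sigma_{J-1}$. So the same arc and chain occur for $W'$. If also $W'\in\Omega$, it follows that
\[\mathcal N\leq R^C\sum_\square I_J(\square)\,V(\square,W').\]
Here $I_J(\square)$ is the indicator of the following $\F_J$-measurable event: the center of $\square$ satisfies the hypothesis of Lemma~\ref{l-green}, and $J$ is one of the indices counted there. The cell containing $p_{J+1}$ has this property by \eqref{e-forward}.

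Take expectations, average over the $\ell$ values of $J$, and use Lemma~\ref{l-green} and \eqref{e-count}. The exceptional events contribute $O(Mk^{-10})$. We obtain
\[\E[\mathbf 1_G\,\mathcal N]\leq R^C\ell^{-19/10}\delta^{-n/2}jM+1\leq R^Ck^{1/10+6b+c+na/2}.\]
This is at most $k^{1/9}$ when $c$ is small.
\end{proof}

\section{Diffusion and equidistribution on CR manifolds}\label{s-proof}

Put $\varepsilon_k=\delta D_k/(2v_k)$, so that $\mathcal A=\frac{v_k}w(T+\varepsilon_k\Delta_b)$. Let $P_\theta$ be the semigroup generated by $T+\varepsilon_k\Delta_b$.

\begin{lemma}\label{l-semigroup}
For $0<\theta\leq1$, the operators $P_\theta$ are uniformly bounded on $C^4(X)$. Their transition densities have $C^1$ norm at most $(\varepsilon_k\theta)^{-C_n}$, where $C_n$ depends only on $n$. For $f$ of mean zero and all $\theta>0$, we have $\|P_\theta f\|_{L^2}\leq e^{-\varepsilon_k\theta/C}\|f\|_{L^2}$.
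\end{lemma}

\begin{proof}
The diffusion is the projection of a stochastic flow on the compact frame bundle, whose vector fields are bounded with all derivatives, uniformly in $k$. The moment bounds for derivatives of such flows \cite{ku} give the first assertion.

The subelliptic estimate $\|f\|_{s+1/2}\leq C(\|\nabla_bf\|_s+\|f\|_s)$ in Sobolev norms \cite{rs} shows that $f_\theta=P_\theta f$ satisfies
\[\frac d{d\theta}\|f_\theta\|_s^2\leq-\frac{\varepsilon_k}C\|f_\theta\|_{s+1/2}^2+C\|f_\theta\|_s^2.\]
Interpolating with $\|f_\theta\|_0\leq\|f\|_0$ and integrating, we get $\|f_\theta\|_s\leq C(\varepsilon_k\theta)^{-s}\|f\|_0$. The same holds for the adjoint. Sobolev's inequality gives the second assertion. The last one holds because $T$ is skew-adjoint and $\Delta_b$ has a spectral gap on the connected manifold $X$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{t-main}]
On $\Omega_0$, Proposition~\ref{p-kernel} shows that, outside a negligible event, linear interpolation from $\Td u$ to $u_k$ is an isotopy of regular zero sets which moves points by $O(k^{-\infty})$. A regular zero curve of a CR map is transverse to $H$, since the kernel of a complex linear map cannot be a real line. So it suffices to follow the zero set of $\Td u$.

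Take $e_0$ at $\varphi_{-1/w}(x)$, and let $p_1$ be the zero on the top nearest to the origin. The flat zero at height one nearest to the origin is almost surely unique and nondegenerate. By \eqref{e-chart} and \eqref{e-close}, with probability tending to one, $p_1$ and the initial point in the theorem lie on the same short rising arc, up to the isotopy.

\emph{Step 1: one block.} Put $j_m=1+mM$ and $\theta_k=Mv_k/w\sim k^{-3c}$. We need $O(k^{4c})$ blocks to cover the time $k^c$. Let $G_m$ and $\mathcal N_m$ be as in Proposition~\ref{p-return} for $j=j_m$. Let $\lambda_m$ be the law of $x_{j_{m+1}}$ given $\F_{j_m}$.

For a smooth $g$, apply Proposition~\ref{p-gen} at each index $i$ of the block to $P_{(j_{m+1}-i-1)v_k/w}\,g$. Its derivatives of weight $l\leq4$ are $O(w^{-l/2}\|g\|_{C^4})$. The term $\mathcal A$ cancels against the change in time. What remains is $O(R^Cw^{-3/2}\|g\|_{C^4})$ at a fresh index, and $O(R^Cw^{-1/2}\|g\|_{C^4})$ at any other index by \eqref{e-crude}. Summing gives
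\[|\lambda_m(g)-P_{\theta_k}g(x_{j_m})|\leq R^Cw^{-1/2}\bigl(1+\E[\mathcal N_m\,|\,\F_{j_m}]\bigr)\|g\|_{C^4}.\]

Let $\mathcal W_m$ be the Wasserstein $1$-distance between $\lambda_m$ and $P_{\theta_k}(x_{j_m},\cdot)$. By mollifying Lipschitz functions, $\mathcal W_m$ is at most a constant times the fourth root of the coefficient of $\|g\|_{C^4}$. Proposition~\ref{p-return} and Jensen's inequality give
\begin{equation}\label{e-wass}
\E[\mathbf 1_{G_m}\mathcal W_m]\leq k^{-1/12}.
\end{equation}

\emph{Step 2: all the events $G_m$ occur.} By Lemma~\ref{l-forward}, on $G_m\cap\Omega$ any $\rho^2k$ consecutive base points lie in a set of diameter $R^C\rho$. Hence the $2\rho$-neighborhood of $\{x_i:i\leq j_m\}$ has volume at most
\[R^Ck^c\rho^{2n-1}\leq R^Ck^c\rho.\]
Test $\lambda_m$ against a $\rho^{-1}$-Lipschitz cut-off supported in this neighborhood. By \eqref{e-wass} and Lemma~\ref{l-semigroup},
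\[\Prob(G_m\setminus G_{m+1})\leq k^{-1/12}\rho^{-1}+R^C(\varepsilon_k\theta_k)^{-C_n}k^c\rho+O(k^{-10})\leq k^{-b/2},\]
provided $c$ is small in terms of $n$. Since $\Prob(G_0)\to1$ and $4c<b/2$, all the $G_m$ occur with probability tending to one.

\emph{Step 3: the coupling.} We construct points $y_m$, with $y_0=x$. Given $\F_{j_m}$ and $y_0,\dots,y_m$, couple $\lambda_m$ optimally with $P_{\theta_k}(x_{j_m},\cdot)$, and couple the latter maximally with $P_{\theta_k}(y_m,\cdot)$. Draw $y_{m+1}$ from the resulting conditional law given $x_{j_{m+1}}$, using independent randomness. Then $(y_m)$ is a Markov chain with transition operator $P_{\theta_k}$.

If $d(x_{j_m},y_m)\leq k^{-1/24}$, the conditional probability that this fails at the next index is at most
\[k^{1/24}\mathcal W_m+C(\varepsilon_k\theta_k)^{-C_n}k^{-1/24}.\]
By \eqref{e-wass} and Step~2, with probability tending to one it never fails. Complete $(y_m)$ by diffusion bridges to a path $Y_k$ with $Y_k(m\theta_k)=y_m$.

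Parametrize the zero curve so that at time $jv_k/w$, $j\geq1$, it passes through the point corresponding to $p_{j+1}$. By Lemma~\ref{l-forward}, its oscillation in a block is at most $R^C\sqrt{M/k}+CM/w=o(k^{-c})$. By Gaussian tail bounds, the oscillation of $Y_k$ in every block is at most $\theta_k^{2/5}=o(k^{-c})$ with overwhelming probability. This proves the theorem.
\end{proof}

\begin{proof}[\bf Proof of Corollaries~\ref{c-equi} and~\ref{c-bm}]
By Lemma~\ref{l-semigroup}, the law of $Y_k$ from any starting point is within $o(1)$ of the normalized volume after time $k^a\log^2k$. This time is $o(k^c)$. So the time average of $f(Y_k)$ over $[0,k^c]$ converges in $L^2$ to the mean of $f$. Theorem~\ref{t-main} and the uniform continuity of $f$ give Corollary~\ref{c-equi}.

If $T$ generates a CR $S^1$ action, it commutes with $\Delta_b$. On invariant functions $\Delta_b$ is the Laplacian of $X/S^1$. So $\pi(Y_k)$ is Brownian motion run at speed $2\varepsilon_k$. Since $2\varepsilon_kk^a/D\to1$ and $a<c$, Corollary~\ref{c-bm} follows.
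\end{proof}

\end{document}
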